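\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}} \newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial} \newcommand{\dt}{\partial_t}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal{O}} \newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}} \newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}} \newcommand{\cT}{\mathcal{T}}
\newcommand{\tD}{\tilde{\Delta}}
\newcommand{\res}{1_{\mathrm{res}}}
\newcommand{\Wo}{W^{\mathrm{old}}} \newcommand{\Wn}{W^{\mathrm{new}}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}
\title[Nonlinear instability of stratified Couette flow]{On the nonlinear instability of stratified Couette flow without thermal diffusion}
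\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional viscous Boussinesq equations without thermal diffusion near Couette flow and an affine temperature profile $\alpha y$, for perturbations which are periodic in coordinates moving with the shear. These states are linearly stable in every Sobolev space. We prove that they are nonlinearly unstable for every $\alpha<0$ and every viscosity: perturbations which are arbitrarily small in $C^\infty$ grow until velocity and temperature reach a fixed size in $L^2$. Thus the suppression of Rayleigh-B\'enard instability by shear does not carry over to the nonlinear equations in any Sobolev class.

The same instability occurs under stable stratification, for every Richardson number $0<\alpha<\frac14$ and small viscosity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

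A viscous fluid which transports heat but does not conduct it is described by the Boussinesq system
\begin{align*}
\dt v+v\cdot\nabla v+\nabla p&=\nu\Delta v+\theta e_2,\\
\dt\theta+v\cdot\nabla\theta&=0,\\
\nabla\cdot v&=0,
\end{align*}
with $\nu>0$. For each $\alpha\in\R$ the pair $v=(y,0)$, $\theta=\alpha y$ is a stationary solution with Richardson number $\alpha$. Hot fluid lies below cold fluid if $\alpha<0$, and above it if $\alpha>0$.

From now on $v$, $\theta$, $\omega$ and $\psi$ denote the perturbations of the velocity, temperature, vorticity and stream function. In the coordinates $(x-ty,y)$ they satisfy
\begin{align}
\label{eq:B}
\begin{split}
\dt\theta+\{\psi,\theta\}+\alpha\p_x\psi&=0,\\
\dt\omega+\{\psi,\omega\}-\nu\Delta_t\omega-\p_x\theta&=0,\qquad \Delta_t\psi=\omega,
\end{split}
\end{align}
where $\{\psi,f\}=\p_x\psi\,\p_yf-\p_y\psi\,\p_xf$, $\nabla_t=(\p_x,\p_y-t\p_x)$, $\Delta_t=\nabla_t\cdot\nabla_t$ and $v=\nabla_t^\perp\psi$. We pose \eqref{eq:B} for mean-free functions on $\T^2=(\R/2\pi\Z)^2$, a setting known as the shearing box. Equivalently, we consider flows on $\T\times\R$ whose initial perturbation is periodic in $y$, and take norms over one period.

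In \cite{Z1} Zillinger showed that shear and vertical viscosity suppress Rayleigh-B\'enard instability in the linearized equations, both for affine profiles and for profiles whose slope is of size at most $\nu^{1/3}$. He asked whether this extends to the nonlinear equations and proved that it does when thermal diffusion is added. He also suggested that Sobolev stability probably fails without this addition. The following is known about the nonlinear problem.
\begin{itemize}
\item With thermal diffusion, stability in Sobolev spaces holds in many settings. See \cite{Z1,DWZ,ZZ,Kn}.
\item Without thermal diffusion, Masmoudi, Said-Houari and Zhao \cite{MSZ} proved asymptotic stability on $\T\times\R$ for $\alpha\ge0$ and localized perturbations in Gevrey classes of order less than $3$. They take $\nu=1$ and note that the proof adapts to small $\nu$.
\item Zillinger \cite{Z2} found echo chains and Gevrey $3$ norm inflation in a simplified \emph{linearization} around traveling waves, for $\alpha=0$. The velocity of his solutions still converges.
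\end{itemize}
Nonlinear echo chains have been constructed for the Euler equations by Deng and Masmoudi \cite{DM}, and for the Vlasov-Poisson equations by Bedrossian \cite{Be} and Luo \cite{Lu}. For the inviscid Boussinesq equations, growth of the vorticity is shown in \cite{BBCD}. These results concern the growth of strong norms or the failure of decay estimates, while the velocity or force field stays small.

Our main result shows that in \eqref{eq:B} echoes destroy Lyapunov stability itself, even if the data are measured in $H^N$ and the solution only in $L^2$.

\begin{thm}
\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $\nu>0$ and suppose that
\begin{align}
\label{eq:range}
\alpha<0,\qquad\text{or}\qquad 0<\alpha<\tfrac14\ \text{ and }\ \alpha\ge C_0\,\nu^{\frac13\sqrt{1-4\alpha}}.
\end{align}
Then there exists $\epsilon_*=\epsilon_*(\alpha,\nu)>0$ such that for every $N\in\N$ and every $\epsilon>0$ there are smooth, mean-free initial data with
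\begin{align*}
\|\theta_0\|_{H^N}+\|\omega_0\|_{H^N}\le\epsilon
\end{align*}
and a time $T>0$ for which the solution of \eqref{eq:B} satisfies
\begin{align*}
\|v\|_{L^2((T,T+1);L^2)}\ge\epsilon_*,\qquad \|\theta\|_{L^2((T,T+1);L^2)}\ge\epsilon_* .
\end{align*}
\end{thm}

\begin{itemize}
\item The linearized evolution is bounded in every $H^N$ and its velocity tends to zero, for all $\alpha$ and $\nu$ (Lemma \ref{lem:linear}). The instability is therefore entirely nonlinear.
\item If $\alpha=0$, then $\|\theta\|_{L^2}$ is conserved and \eqref{eq:energy} below gives stability in $L^2$. So the nonlinear threshold for unstable stratification is exactly $\alpha=0$, however large the viscosity.
\item Every fixed $\alpha\in(0,\frac14)$ satisfies \eqref{eq:range} for small $\nu$. The instability thus reaches up to the Miles-Howard value \cite{Mi,Ho}. For small $\nu$ the condition also holds on the whole interval $2C_0\nu^{1/3}\le\alpha\le\frac15$.
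\item The data are finely tuned, and we make no claim about generic data. We use isotropic viscosity, as in \cite{MSZ,Z2}. Purely vertical viscosity and perturbations of finite energy on $\T\times\R$ are not covered.
\end{itemize}

The proof realizes a scenario from the physics literature, in which the nonlinearity feeds the result of transient growth back into growing waves \cite{TTRD,CZTL,Li}. A traveling wave is amplified once, at its resonant time. We use an echo to reverse it with almost no loss, so that it is amplified again, and we repeat this as often as needed. Traveling waves as carriers of echo chains are taken from \cite{DZ,Z2}. Coordinates adapted to the flow were used in \cite{BM}, and approximate solutions of high order in \cite{Gr}. The new ingredients are the reversal, which is given by a Blaschke factor, and a way of steering echo chains by prescribing each Fourier mode at its own resonant time.

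The article is organized as follows:
\begin{itemize}
\item In Section \ref{sec:model} we estimate the amplification of a traveling wave and describe the reversal. This leads to three questions Q1--Q3.
\item Section \ref{sec:linear} treats the linearized equations around one wave.
\item In Section \ref{sec:reverse} we construct one reversal up to arbitrarily high order and show that the remaining errors can be compensated by the initial data.
\item In Section \ref{sec:nonlinear} we join many reversals and prove Theorem \ref{thm:main}.
\end{itemize}

\subsection{Notation}

We write $\jb t=(1+t^2)^{1/2}$, and $f_p$ for the Fourier coefficient of $f$ at $p=(k,\xi)\in\Z^2\setminus\{0\}$. Sequences are identified with functions on $\T^2$. The multiplier $\Lambda=|\nabla_t|$ has the symbol
\begin{align*}
|p|_t=(k^2+(\xi-kt)^2)^{1/2}\ge1 .
\end{align*}
For $k\ne0$ we call $t_p=\xi/k$ the \emph{resonant time}, so that $|p|_t=|k|\jb{t-t_p}$. The modes with a given $\xi$ form a \emph{fiber}. The norm of $L^2=\ell^2$ is $\|\cdot\|$, and $H^s$ is defined by the weight $|p|_0^s$. On a time interval $I$ we use
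\begin{align*}
[f]_r=\Big(\sum_p\|f_p\|_{L^r(I)}^2\Big)^{1/2},\qquad r\in\{1,\infty\}.
\end{align*}
Note that $[f]_1\le\|f\|_{L^1L^2}$ and $\|f\|_{L^\infty L^2}\le[f]_\infty$. Since $\{\phi,f\}=\nabla_t^\perp\phi\cdot\nabla_tf=\nabla_t\cdot(f\nabla_t^\perp\phi)$,
\begin{align}
\label{eq:bracket}
|\{\phi,f\}_p|\le\sum_q\min(|p|_t,|p-q|_t)\,|q|_t\,|\phi_q|\,|f_{p-q}| .
\end{align}

For $n\in\Z$ the map $(t,x,y)\mapsto(t-n,x+ny,y)$ preserves \eqref{eq:B}, $k$ and $|p|_t$. We call the new variables the \emph{frame of time $n$}.

Solutions of \eqref{eq:B} satisfy
\begin{align}
\label{eq:energy}
\tfrac{d}{dt}\|\omega\|^2+\nu\|\nabla_t\omega\|^2\le\nu^{-1}\|\theta\|^2,\qquad\|\omega\|\le\|\nabla_t\omega\|.
\end{align}
Smooth data have unique global smooth solutions, which depend continuously on the data. This is shown in \cite{Ch,HL} without shear. The proof carries over, since $\alpha\p_x\psi$ is of lower order and, on bounded time intervals, $\Delta_t$ is uniformly elliptic with coefficients independent of $(x,y)$.

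The constants in $\lesssim$ depend only on $\alpha$ and $\nu$. Constants $C$ may depend on all fixed parameters, but never on the large time scales $\tau$ or on the controls $b$ introduced below. In expressions $\tau^C$ the exponent is an absolute constant and $\tau$ is large.

\section{Model Case: Amplification of Traveling Waves}
\label{sec:model}

For $s\le t$ we have $\int_s^t|p|_{t'}^2dt'\ge\frac14(t-s)\max(|p|_s,|p|_t)^2$. Hence the solution of $\dot g+\nu|p|_t^2g=R$ with $g(t_0)=0$ satisfies
\begin{align}
\label{eq:heat}
\|g\|_{L^r(t_0,t)}\le\tfrac4\nu\big\||p|^{-2}_\cdot R\big\|_{L^r(t_0,t)},\qquad |g(t)|\le\tfrac4\nu|p|_t^{-2}\|R\|_{L^\infty(t_0,t)}
\end{align}
for $r\in\{1,\infty\}$. A non-zero initial value adds $\frac4\nu|p|_{t_0}^{-2}|g(t_0)|$ to the $L^1$ bound. If $t_0=-\infty$, the condition $g(t_0)=0$ means that Duhamel's formula starts at $-\infty$.

We first recall linear stability, which is not new (compare \cite{Z1,MSZ}).

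\begin{lem}
\label{lem:linear}
For all $\alpha\in\R$ and $\nu>0$, the solutions of the linearization of \eqref{eq:B} at zero satisfy $\|(\theta,\omega)(t)\|_{H^N}\lesssim\|(\theta_0,\omega_0)\|_{H^N}$, and $\omega(t)\to0$ in $H^N$.
\end{lem}

\begin{proof}
Each mode solves $\dot\theta_p=i\alpha k|p|_t^{-2}\omega_p$ and $\dot\omega_p+\nu|p|_t^2\omega_p=ik\theta_p$. By \eqref{eq:heat},
\[
|\theta_p(t)|\lesssim|\theta_p(0)|+|\omega_p(0)|+\int_0^t|k||p|_s^{-2}|\theta_p|\,ds .
\]
Since $\int_\R|k||p|_s^{-2}ds\le\pi$, Gronwall's inequality bounds $\theta_p$. Then \eqref{eq:heat} bounds $\omega_p$ and shows that it tends to zero.
\end{proof}

Functions of $x$ alone have vanishing brackets. They give the exact traveling wave solutions of \cite{Z2}. For $k\ne0$, the pair $(\theta,\omega)=(\Theta_k,ikw_k)e^{ikx}$ solves \eqref{eq:B} if
\begin{align}
\label{eq:ode}
\dot\Theta_k=-\alpha\jb t^{-2}w_k,\qquad\dot w_k=-\nu k^2\jb t^2w_k+\Theta_k .
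\end{align}
We fix the solution with $\Theta_k(-\infty)=1$ and $w_k(-\infty)=0$, which is obtained by Volterra iteration. As above, $|\Theta_k|\lesssim1$ and $|w_k|\lesssim k^{-2}\jb t^{-2}$. We define the \emph{displacements} and the \emph{gain} by
\begin{align*}
D_k=\int_\R\jb t^{-2}w_k\,dt,\qquad S=\Theta_1(+\infty)=1-\alpha D_1 .
\end{align*}
As $|k|\to\infty$ we have $\Theta_k\to1$ and $\nu k^2\jb t^2w_k\to1$, and therefore $k^2D_k\to\frac{\pi}{2\nu}$.

The assumption \eqref{eq:range} enters only through the next lemma.

\begin{lem}
\label{lem:gain}
If \eqref{eq:range} holds, then $|S|>1$ and $D_k\gtrsim k^{-2}$ for all $k\ne0$.
\end{lem}

\begin{proof}
If $\alpha<0$, then \eqref{eq:ode} preserves positivity. Hence $D_k>0$ and $S>1$.

Let $0<\alpha<\frac14$ and write $\alpha=\lambda(1-\lambda)$ with $1-2\lambda=\sqrt{1-4\alpha}$. We take $k=1$ and drop the index. Steps 1 and 2 hold for every viscosity. Applied with $\nu k^2$ in place of $\nu$, they show that $D_k>0$.

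\step{Step 1 (negative times):}
The function $u=w\exp(\frac\nu2\int_0^t\jb s^2ds)$ is positive near $-\infty$, decays rapidly there, and solves
\[
\ddot u+\big(\nu t-\tfrac{\nu^2}4\jb t^4+\alpha\jb t^{-2}\big)u=0 .
\]
As long as $t<0$ and $u>0$, it follows that
\[
\tfrac d{dt}\Big(|t|^{2\lambda}\tfrac d{dt}(|t|^{-\lambda}u)\Big)=|t|^\lambda(\ddot u+\alpha t^{-2}u)>0 .
\]
Thus $|t|^{-\lambda}u$ increases and $w>0$ on $(-\infty,0)$.

\step{Step 2 (positive times):}
If $w$ has no zero, then $D>0$ and $S\le\Theta(0)$. Otherwise let $t_0\ge0$ be its first zero. Then $\Theta(t_0)=\dot w(t_0)<0$ and $\Theta(t_0)\le\Theta(0)$. For $t\ge t_0$ the quotient $z=w/\Theta$ solves
\[
\dot z=1-\nu\jb t^2z+\alpha\jb t^{-2}z^2,\qquad z(t_0)=0 .
\]
The function $t/(1-\lambda)$ is a supersolution, so $0\le z\le t/(1-\lambda)$. Then $\dot z+\nu\jb t^2z\le2$, and hence $z\le8\nu^{-1}\jb t^{-2}$. We use the first bound for $t\le T:=\nu^{-1/3}$ and the second one afterwards. This gives
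\[
S=\Theta(t_0)\exp\Big(-\alpha\int_{t_0}^\infty\jb t^{-2}z\,dt\Big)\le e^{-1}\jb T^{-\lambda}\Theta(t_0)<0 .
\]
In particular $D=(1-S)/\alpha>0$.

\step{Step 3 (size of the gain):}
Here $c>0$ denotes absolute constants. The assumption reads $\alpha T^{1-2\lambda}\ge C_0$, so $T$ is large. For $t\le0$ we have $\Theta\le1$ and thus $w\le\nu^{-1}\jb t^{-2}$. Hence $\Theta\ge\frac12$ on $(-\infty,-T]$, and Duhamel's formula on $[-2T,-T]$ gives $w(-T)\ge cT$. By Step 1, $w\ge cT^{1-\lambda}$ on $[-2,-1]$. Therefore $\Theta(0)\le1-c\alpha T^{1-\lambda}$. For $C_0$ large, Step 2 now gives $S\le-c\alpha T^{1-2\lambda}<-1$.
\end{proof}

Thus the real wave
\begin{align*}
W_A(t)=\big(A\Theta_1(t)\cos x,\,-Aw_1(t)\sin x\big)
\end{align*}
changes its amplitude from $A$ to $SA$ around $t=0$. To use this gain a second time, we fix $a\in(0,1)$ with $a|S|>1$ and set
\begin{align*}
h(x)=2\arg(1+ae^{2ix}),\qquad B(x)=\frac{a+e^{2ix}}{1+ae^{2ix}} .
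\end{align*}
The function $h$ is smooth and mean-free. The Blaschke factor $B$ has modulus one, mean $a$, and only non-negative even frequencies. Therefore
\begin{align}
\label{eq:F}
F:=e^{-ix+ih}=e^{ix}\overline B=ae^{ix}+\sum_{j\le-1}F_je^{ijx}.
\end{align}
At a late time $\tau$ the temperature of $W_A$ is close to $SA\cos(\tau y-x)$ in physical variables. A vertical displacement by $-h/\tau$ turns it into $SA\operatorname{Re}(Fe^{i\tau y})$. The part $aSA\cos(\tau y+x)$ is then unmixed by the shear and becomes the wave $W_{aSA}$. By \eqref{eq:F}, the resonant times of all other parts lie in the past.

The difficulty is that echo chains amplify errors faster than any power of $\tau$. We have to answer three questions.
\begin{enumerate}
\item[Q1] Which perturbations can pass through the resonance of a wave without setting off echo chains?
\item[Q2] Can the flow produce the displacement by itself, starting from a perturbation of size $\tau^{-M}$ with $M$ arbitrary?
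\item[Q3] Can the cycle be repeated in the presence of the other parts of \eqref{eq:F}?
\end{enumerate}
They are treated in Sections \ref{sec:linear}, \ref{sec:reverse} and \ref{sec:nonlinear}, respectively. In the following $\epsilon_0>0$ is a small constant depending only on $\alpha$ and $\nu$, and all waves have amplitude $0<|A|\le|S|\epsilon_0$.

\section{The Linearized Equations around a Traveling Wave}
\label{sec:linear}

\subsection{Prescribing Resonant Values}

Given $\eta(t)$, we replace each unknown $f$ by $f(t,x,y+\eta(t)\cos x)$. This multiplies the fiber $\xi$ by $e^{i\xi\eta\cos x}$, and it preserves $L^2$ norms and brackets. In these \emph{adapted coordinates} \eqref{eq:B} reads
\begin{align}
\label{eq:adapted}
\begin{split}
\dt\theta+\{\Psi,\theta\}+\alpha X\psi&=0,\\
\dt\omega+\{\Psi,\omega\}-\nu\tD\omega-X\theta&=0,\qquad\tD\psi=\omega,
\end{split}
\end{align}
where $\Psi=\psi-\dot\eta\sin x$, $X=\p_x+\eta\sin x\,\p_y$ and $\tD=X^2+(\p_y-tX)^2$. The wave $W_A$ keeps its form. It has $\Psi=0$ for both of the choices
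\begin{align*}
\eta_\pm(t)=A\int_{\pm\infty}^t\jb s^{-2}w_1(s)\,ds,\qquad\text{and}\quad|\eta_\pm(t)|\lesssim|A|\jb t^{-3}\ \text{ for }\pm t\ge0 .
\end{align*}

Suppose that $|\eta|\le\kappa\jb t^{-3}$ with $\kappa$ small. The operators $X$ and $\tD$ couple $p=(k,\xi)$ only to $p'=(k',\xi)$ with $|k-k'|\le2$. With $\ell=\min(|p|_t,|p'|_t)$ we have
\[
|\xi|\le\jb t\ell,\qquad|\xi|\le|p'|_t+\jb t|k'|,\qquad\max(|p|_t,|p'|_t)\le3\jb t\ell .
\]
Hence the matrix entries of $\tD-\Delta_t$ are
\[
\lesssim|\eta|\jb t|\xi|(|p|_t+|p'|_t)+\eta^2\jb t^2\xi^2\lesssim\kappa\ell^2 .
\]
Those of $X-\p_x$ are at most $|\eta\xi|\le\kappa\ell$. Moreover,
\[
|\eta\xi|\,|p|_t\,|p'|_t^{-2}\le3\kappa\big(\jb t^{-2}+\jb t^{-1}|k'||p'|_t^{-1}\big),
\]
which is $\lesssim\kappa$ in $L^1_t\cap L_t^\infty$. Let $\gamma_p>0$ be a weight which changes by at most a factor $10$ when $k$ changes by one. Using a Neumann series for $\tD^{-1}$, we obtain for $r\in\{1,\infty\}$
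\begin{align}
\label{eq:metric}
\begin{split}
[\gamma\Lambda^{-2}(\tD-\Delta_t)g]_r+[\gamma\Lambda^2(\tD^{-1}-\Delta_t^{-1})g]_r&\lesssim\kappa[\gamma g]_r,\\
[\gamma(X-\p_x)\phi]_r\lesssim\kappa[\gamma\Lambda\phi]_r,\qquad
[\gamma\Lambda^{-2}(X-\p_x)f]_r&\lesssim\kappa[\gamma\Lambda^{-1}f]_\infty .
\end{split}
\end{align}
These bounds also hold if the time interval is split in two parts, and on each part the coordinates are adapted to a wave in its own frame.

Let $I$ be a closed interval with left end point $t_0\ge-\infty$. Fix $K\ge1$ with $K^2\ge8\pi|\alpha|/\nu$. For $k\ne0$ let $s_p$ be the point of $I$ closest to $t_p-K$. For $k=0$ let $s_p=t_0$. We call $f_p(s_p)$ the \emph{resonant value} of $f_p$ and consider
\begin{align}
\label{eq:bvp}
\begin{split}
\dt f+\{\phi,\bar\theta\}+\alpha X\phi&=R_1,\qquad f_p(s_p)=c_p,\\
\dt g+\{\Psi,g\}+\{\phi,\bar\omega\}-\nu\tD g-Xf&=R_2,\qquad g(t_0)=g_0,
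\end{split}
\end{align}
with $\tD\phi=g$, and with $g_0=0$ if $t_0=-\infty$. This is the linearization of \eqref{eq:adapted} at $(\bar\theta,\bar\omega)$, except that the term $\{\Psi,f\}$ is missing. In contrast to the initial value problem, it shows no echo growth.

\begin{lem}
\label{lem:bvp}
There is $\epsilon_1=\epsilon_1(\alpha,\nu)>0$ with the following property. Let $\gamma$ be as in \eqref{eq:metric}, let $\gamma_{p+q}\le\Gamma_q\gamma_p$, and suppose that
\[
\kappa+\sum_q\Gamma_q\sup_I\big(|\bar\theta_q|+|\bar\omega_q|+|q|_t|\Psi_q|\big)\le\epsilon_1 .
\]
Then \eqref{eq:bvp} has a unique solution for which the left-hand side of \eqref{eq:bvpest} is finite, and
\begin{align}
\label{eq:bvpest}
\begin{split}
[\gamma\Lambda^{-1}f]_\infty+[\gamma g]_1\lesssim{}&\big\|\big(\gamma_p|p|_{s_p}^{-1}c_p\big)_p\big\|+\|\gamma\Lambda^{-2}g_0\|\\
&+[\gamma\Lambda^{-1}R_1]_1+[\gamma\Lambda^{-2}R_2]_1 .
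\end{split}
\end{align}
If $g_0=0$, the second equation alone implies
\begin{align}
\label{eq:gest}
[\gamma g]_r+[\gamma\Lambda^2\phi]_r\lesssim[\gamma\Lambda^{-2}(Xf+R_2)]_r,\qquad r\in\{1,\infty\}.
\end{align}
\end{lem}

\begin{proof}
First let $\eta$, $\bar\theta$, $\bar\omega$ and $\Psi$ vanish, so that the modes decouple. For $k=0$ the claim follows from \eqref{eq:heat}. For $k\ne0$ write $f_p=f'+f''$, where
\[
f'(t)=c_p+\int_{s_p}^tR_{1,p}\,ds,\qquad f''(t)=i\alpha k\int_{s_p}^t|p|_s^{-2}g_p\,ds .
\]
If $t\in I$ and $t<s_p$, then $s_p\le t_p-K$. If $t\in I$ and $t>s_p$, then $s_p\ge t_p-K$. So for $s$ between $s_p$ and $t$ we have $|p|_s\lesssim|p|_t$. For fixed $s$, the integral of $|k||p|_t^{-2}$ over all such $t$ is $\lesssim|p|_s^{-1}$. Hence
\[
\big\||p|_t^{-1}f'\big\|_{L^\infty}+\big\|k|p|_t^{-2}f'\big\|_{L^1}\lesssim|p|_{s_p}^{-1}|c_p|+\big\||p|_t^{-1}R_{1,p}\big\|_{L^1}.
\]
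By \eqref{eq:heat}, the function $G(t)=\int_{t_0}^t|g_p|$ then satisfies
\[
G(t)\le G_0+\frac4\nu\int_{t_0}^t|k||p|_s^{-2}|f''|\,ds,
\]
where $\gamma_pG_0$ is bounded by a multiple of the contribution of $p$ to the right-hand side of \eqref{eq:bvpest}. For $t\le s_p$ we have $|f''|\le|\alpha|K^{-2}G(s_p)$. By the choice of $K$, the problem on $[t_0,s_p]$ is a contraction and $G(s_p)\le2G_0$. For $t\ge s_p$ we solve forward in time. There $|f''|\le|\alpha|G$, and Gronwall's inequality gives $G\lesssim G_0$.

In the general case we move all other terms to the right-hand side. By \eqref{eq:bracket} and \eqref{eq:metric}, their contribution is $\lesssim\epsilon_1([\gamma\Lambda^{-1}f]_\infty+[\gamma g]_1)$, so a Neumann series converges. In the same way \eqref{eq:gest} follows from \eqref{eq:heat}.
\end{proof}

\subsection{Crossing the Resonant Time}

Now let $(\bar\theta,\bar\omega)=W_A$. We use $\eta_-$ on $I=(-\infty,0]$ and $\eta_+$ on $I=[0,\infty)$. Then $\Psi=0$, so \eqref{eq:bvp} is the full linearization, and the fibers decouple. Let $P$ be the projection onto $|k|\le|\xi|^{1/3}$ and let $P^\perp=1-P$.

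We claim that there is $\xi_0=\xi_0(\alpha,\nu)$ such that, in each fiber with $|\xi|\ge\xi_0$,
\begin{align}
\label{eq:halfline}
Pc=0\quad\Longrightarrow\quad[f-c]_\infty\le\tfrac1{100}\|c\|+C|\xi|^{-1}\|g_0\|+C|\xi|([R_1]_1+[R_2]_1).
\end{align}
Indeed, take $\gamma_p=\min(\jb k,|\xi|^{1/3})^{-2}$. Integrating the first equation gives
\[
[f-c]_\infty\lesssim(|A\xi|+|\xi|^{2/3})[\gamma g]_1+[R_1]_1 .
\]
By Lemma \ref{lem:bvp}, $[\gamma g]_1\lesssim|\xi|^{-1}\|c\|+\xi^{-2}\|g_0\|+[R_1]_1+[R_2]_1$. This proves \eqref{eq:halfline}. The argument remains valid with the additional weight $(1+|p|_0/(2+2|s|))^s$, for any $s\in\R$.

A \emph{control} is a sequence $b$ supported in $\{|\xi|\ge\xi_0,\ |k|>|\xi|^{1/3}\}$. Let $u_A[b]=(f_b,g_b)$ be the solution on $(-\infty,0]$ with $c=b$ and $R_1=R_2=0$, and let $\phi_b$ be its stream function. Its value at $t=0$, written in the original coordinates, is denoted by $V_Ab$. By \eqref{eq:halfline} and \eqref{eq:gest}, $V_A$ is bounded on every $H^s$. It commutes with complex conjugation. For $t\le0$ we also have
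\begin{align}
\label{eq:ancient}
|f_{b,p}|+1_{k=0}\jb t|f_{b,p}|+\jb t^2\big(|g_{b,p}|+|p|_t^2|\phi_{b,p}|\big)\le C_s|p|_0^{-s}\|b\|_{H^{s+3}} .
\end{align}
For $g_b$ and $\phi_b$ this follows from \eqref{eq:gest} on $(-\infty,t]$, since $|k||p|_t^{-2}+|\eta\xi|\lesssim\jb\xi^2\jb t^{-2}$. For the modes $k=0$ of $f_b$ we then integrate the first equation from $-\infty$.

At $t=0$ the passage from the coordinates $\eta_-$ to the coordinates $\eta_+$ is the unitary multiplication operator $\cJ=e^{-i\xi AD_1\cos x}$. By stationary phase, the $n$-th Fourier coefficient of $e^{i\lambda\cos x}$ is $O(|\lambda|^{-1/2})$, uniformly for $|n|\le|\lambda|/2$. Estimating the Hilbert-Schmidt norm, we obtain in the fiber $\xi$
\begin{align}
\label{eq:spread}
\|1_{|k|\le\ell}\,\cJ P\|\le C_A\,\ell^{1/2}|\xi|^{-1/3},\qquad1\le\ell\le|\xi|^{2/3}.
\end{align}
So the modes which start echo chains before $t=0$ are almost orthogonal to those which do so afterwards. This answers Q1.

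\begin{lem}
\label{lem:cross}
There are linear choices of a control $b$ with the following properties.
\begin{enumerate}
\item[(i)] Let $T\ge1$ and let $R_1,R_2\in L^1((0,T);L^2)$ be supported in $|\xi|\le T$. For a suitable $b$, the solution of the linearization at $W_A$ with these sources and initial data $V_Ab$ satisfies
\[
\|b\|+\|f\|_{L^\infty((0,T);L^2)}\le C_AT\,\|(R_1,R_2)\|_{L^1L^2}.
\]
\item[(ii)] Let $f_0$ be smooth and supported in $|\xi|\ge\xi_0$. There is a smooth $b$, supported in the same fibers, such that $V_Ab=(f_0+\cJ Pz,\,g_0)$ in the coordinates $\eta_+$, with $\|b\|+\|z\|+\|g_0\|\lesssim\|f_0\|$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\xi_1$ be large depending on $A$. In the fibers $|\xi|\le\xi_1$ we take $b=0$. On $[0,\xi_1]$ the $L^2$ energy estimate and Gronwall's inequality suffice. On $[\xi_1,\infty)$ all $s_p$ equal $\xi_1$, so Lemma \ref{lem:bvp} applies to the initial value problem. It bounds $[g]_1$, and the first equation then bounds $[f]_\infty$.

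For $|\xi|>\xi_1$ we join $u_A[b]$ to the solution on $[0,\infty)$ with resonant values $c=P^\perp c$ and with $g_0=\cJ g_b(0)$. By \eqref{eq:halfline}, the temperatures agree at $t=0$ if
\[
\cJ b-c+E(b,c)=z .
\]
Here $E$ is linear with $\|E(b,c)\|\le\frac1{50}(\|b\|+\|c\|)$, and $\|z\|\le C|\xi|\|(R_1,R_2)\|_{L^1L^2}$. The choice $b=P^\perp\cJ^{-1}Pz$, $c=P^\perp(\cJ b-z)$ gives
\[
\cJ b-c-z=-P\cJ P\cJ^{-1}Pz .
\]
By \eqref{eq:spread} it solves the equation up to an error of norm at most $\|z\|/2$. Iterating gives an exact solution.

(ii) By \eqref{eq:halfline} and its weighted versions, the map $b\mapsto P^\perp f_b(0)$ is within $\frac1{100}$ of the identity. We solve $P^\perp f_b(0)=P^\perp\cJ^{-1}f_0$ and set $z=f_b(0)-\cJ^{-1}f_0$.
\end{proof}

\section{Echoes can Reverse a Traveling Wave}
\label{sec:reverse}

Let $0<|A|\le\epsilon_0$ and let $\tau$ be a large integer. We work on $I=[-\tau,\tau]$, with the reversal at $t=0$. Let $\Wo$ be the wave which equals $W_A$ in the frame of time $-\tau$. Let $\Wn$ be the wave which equals $W_{aSA}$ in the frame of time $\tau$. Their frequencies are $\pm(1,-\tau)$ and $\pm(1,\tau)$.

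Fix a smooth cut-off $\chi$ with $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. For $t<0$ we adapt the coordinates to $\Wo$, using $\chi(\cdot/\tau^{0.9})\eta_+$ in its frame. For $t>0$ we adapt them to $\Wn$, using $\chi(\cdot/\tau^{0.9})\eta_-$ in its frame. We set
\begin{align*}
t_1=-\tau+\tau^{0.99},\qquad\varrho_p=1+|k|+|\xi|/\tau .
\end{align*}
On $I$ we have $\frac14\varrho_p\le|p|_t\le2\tau\varrho_p$.

For a sequence $\varphi$ supported in $k\ne0$ we define the \emph{pulse} $\Pi\varphi$ by
\begin{align*}
(\Pi\varphi)_p(t)=\frac{ik\varphi_p}{\tau D_k}\,(\Theta_k,ikw_k)(t-t_p).
\end{align*}
It solves the linear part of \eqref{eq:B}. Its stream function has the coefficients
\[
\frac{\varphi_p}{\tau D_k}\,\frac{w_k(t-t_p)}{\jb{t-t_p}^2},
\]
which are $\lesssim\tau^{-1}|\varphi_p|\jb{t-t_p}^{-4}$ and have time integral $\varphi_p/\tau$.

The reversal is carried out by $(\theta^h,\omega^h)=\Pi(-\p_x^{-1}h)$. Let $\psi^h$ be its stream function and put $h(t,x)=-\tau\int_{-\infty}^t\p_x\psi^h\,ds$. As $t\to-\infty$ and $t\to+\infty$, this function tends to $0$ and to $h$, respectively, at the rate $\jb t^{-3}$ in every $C^n$. Transport by $\psi^h$ from time $s$ to time $t$ is the multiplication by
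\begin{align*}
\Phi_{t,s}=e^{i\xi(h(t,x)-h(s,x))/\tau}.
\end{align*}

\subsection{Approximate Solutions}

The next cycle will need a control $b$ of its own, so the reversal has to deliver it along with the new wave.

\begin{prop}
\label{prop:approx}
For every $M\in\N$ there is $s(M)\in\N$ such that the following holds for large $\tau$. For each real, finitely supported control $b$ with $\|b\|_{H^{s(M)}}\le\tau^{-1.6}$ there is a real pair $\bar U=(\bar\theta,\bar\omega)$ on $I$ with these properties.
\begin{enumerate}
\item[(a)] $\bar U=\Wo$ for $t\le t_1$. The residual $(\bar R_1,\bar R_2)$ of $\bar U$ in \eqref{eq:B} has norm at most $\tau^{-M}$ in $L^1H^2\times L^2H^2$, in the frame of time $-\tau$.
\item[(b)] In the frame of time $\tau$, and for $i=1,2$,
\[
\|\bar U|_{t=\tau}-W_{aSA}(0)-V_{aSA}b\|_{H^{-i}}\le C(\tau^{-i}+\tau^{-1.8}).
\]
\item[(c)] In adapted coordinates we have $\Psi=\psi^h+\psi'$ and
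\[
\sum_p\varrho_p^2\sup_I(|\bar\theta_p|+|\bar\omega_p|)\lesssim|A|,\qquad\sum_p\varrho_p^{20}\big\||p|_t\psi_p'\big\|_{L^1\cap L^\infty}\le C\tau^{-1.6}.
\]
With $\varrho_p^{20}$ in place of $\varrho_p^2$, the first sum is at most $C$.
\end{enumerate}
The pair $\bar U$ and its residual depend continuously on $b$ in these norms.
\end{prop}

We need some more notation. Write $\xi=m\tau+\xi'$ with $m\in\Z$ and $|\xi'|\le\tau/2$. The weight $\mu_p=\varrho_p+|\xi'|$ is subadditive, and $\sum_p\mu_p^{-4}\lesssim1$. On $I_1=[t_1,\tau]$ we write $f=\cO_r(\delta)$ if $[\mu^sf]_r\le C_s\delta$ for all $s$. We write $f=\cO(\delta)$ if this holds for both $r=1$ and $r=\infty$. Powers of $k$, $m$ and $\xi'$ are thus harmless, and we omit them in pointwise bounds. By \eqref{eq:bracket},
\begin{align}
\label{eq:rule}
\Lambda\phi=\cO(\delta),\quad f=\cO_\infty(\delta')\quad\Longrightarrow\quad\Lambda^{-1}\{\phi,f\}=\cO(\delta\delta').
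\end{align}
A residual in \eqref{eq:adapted} has \emph{order} $\beta$ if $\Lambda^{-1}\bar R_1=\cO_1(\tau^{-\beta})$ and $\Lambda^{-2}\bar R_2=\cO(\tau^{-\beta})$.

We call $p$ \emph{low} if $\mu_p\le\tau^{0.001}$. In the classes above, the remaining modes are smaller than any power of $\tau$. We call $p$ \emph{resonant} at time $t$ if it is low and $|p|_t\le\tau^{0.95}$, and we write $\res$ for the corresponding cut-off. For $k\ne0$ resonance forces $|t-\tau m/k|\le2\tau^{0.95}$. Distinct values of $\tau m/k$ for low modes differ by at least $\tau^{0.998}$. So a low mode is resonant somewhere on $I_1$ exactly if $k=m=0$ or $-1<m/k\le1$. Its resonant times then form an interval containing $s_p$.

\begin{lem}
\label{lem:quiet}
Let $f=\cO_\infty(\delta)$ and $\res\Lambda^{-1}f=\cO_\infty(\delta\tau^{-1.9})$. Then the solution $g=\cG f$ of $\dt g=\nu\tD g+Xf$, $g(t_1)=0$, satisfies
\[
g=\cO(\delta\tau^{-0.94}),\qquad\Lambda^{-1}g,\ \Lambda\tD^{-1}g=\cO(\delta\tau^{-1.89}).
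\]
\end{lem}

\begin{proof}
We have $\int_I|k||p|_t^{-1}dt\lesssim\log\tau$. By \eqref{eq:metric} and \eqref{eq:gest}, $\Lambda^{-1}f=\cO_\infty(\delta')$ therefore implies that $g$ and $\Lambda^2\tD^{-1}g$ are $\cO(\delta'\log\tau)$. This settles the resonant part of $f$ and the part which is not low.

For the remaining part it applies with $\delta'=\delta\tau^{-0.95}$. It then suffices to show that $g_p(t)$ and $(\tD^{-1}g)_p(t)$ are negligible if $p$ is low and $|p|_t\le\frac12\tau^{0.95}$. If $t\le\tau-2\tau^{0.9}$, the modes are decoupled and $p$ is unforced on $[t-\tau^{0.94},t]\cap I_1$. For later $t$ we must have $m=k$. In that case the whole fiber of $p$, taken in the frame of time $\tau$, is unforced on $[\tau-\tau^{0.94},\tau]$. Since $-\tD\ge1$, in both cases $g$ vanishes there or is damped by a factor $\exp(-\nu\tau^{0.94}/2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
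We argue as if $\|b\|_{H^s}\le C_s\tau^{-1.6}$ for all $s$. The construction has finitely many steps, and each step bounds any one norm by finitely many earlier ones. So only one value $s(M)$ is actually used. Each step is continuous in $b$.

\step{Step 1 (leading order):}
Set
\[
\theta^\circ=SA\cos(\tau y-x+h(t,x)),\qquad\vartheta=\theta^\circ-aSA\cos(\tau y+x),
\]
so that $\dt\theta^\circ+\{\psi^h,\theta^\circ\}=0$. The mode $(j,\tau)$ is resonant on $I_1$ only if $j\le-2$ and $t\le-\tau^{0.99}$, or if $j\ge1$ and $t\ge\tau^{0.99}$. Hence \eqref{eq:F} gives
\begin{align}
\label{eq:onesided}
\res\vartheta=\cO_\infty(\tau^{-2.9}).
\end{align}
This remains true if the thresholds for low and resonant modes are doubled.

Let $d=\jb{\tau-t}$. Let $(f_b,g_b)=u_{aSA}[b]$, taken in the frame of time $\tau$ and regarded as a function of the present adapted coordinates. By \eqref{eq:ancient}, the functions $f_b$, $d^2g_b$ and $d^2\Lambda^2\phi_b$ are $\cO_\infty(\tau^{-1.6})$, and their modes with $m\ne k$ are negligible. Let $\vartheta_b=0$ for $t\le t_2:=\tau-\tau^{0.9}$, and let $\dt\vartheta_b=-\{\phi_b,\vartheta\}$ afterwards. Then $\vartheta_b=\cO_\infty(\tau^{-0.6})$. After $t_2$ the resonant modes are the low modes with $m=k$, so $\vartheta_b$ also satisfies \eqref{eq:onesided}. Thus Lemma \ref{lem:quiet} applies to $\vartheta+\vartheta_b$ with $\delta=1$. We define
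\[
U'=\Wn+(\theta^h,\omega^h)+(f_b,g_b)+\big(\vartheta+\vartheta_b,\ \cG(\vartheta+\vartheta_b)\big).
\]
Its residual on $I_1$ has order $1.8$, as the following list shows.
\begin{itemize}
\item The pair $(\theta^h,\omega^h)$ solves the linear part of \eqref{eq:adapted} for $t\le\tau-2\tau^{0.9}$. Afterwards $\Lambda^{-1}\theta^h=\cO_\infty(\tau^{-2})$ and $\omega^h=\cO(\tau^{-2})$. By \eqref{eq:metric} the error has order $2$.
\item The pair $(f_b,g_b)$ solves the linearization at $\Wn$ for $t\ge t_2$. Before $t_2$ we have $g_b,\Lambda^2\phi_b=\cO(\tau^{-2.5})$ and $d^{-3}f_b=\cO(\tau^{-3})$. The error has order $2.5$.
\item We have $\Lambda(\Psi-\psi^h-\phi_b)=\cO(\tau^{-1.8})$. Indeed, the part of the stream function of $\Wn$ which is not removed by the coordinates is $O(d^{-4})$ and vanishes for $t\ge t_2$. The other parts are smaller, by Lemma \ref{lem:quiet} and the first two items. By \eqref{eq:rule}, brackets with this difference have order $1.8$. So does the term $\alpha X\tD^{-1}\cG(\vartheta+\vartheta_b)$.
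\item The term $\{\phi_b,\vartheta\}$ cancels $\dt\vartheta_b$ for $t\ge t_2$ and has order $2.5$ before. The brackets of $\phi_b$ with $\Wn$ were counted above. All its other brackets have order at least $2.2$.
\item The term $\{\psi^h,\theta^\circ\}$ cancels $\dt\vartheta$, and $\{\psi^h,\theta^h\}=\{\psi^h,\omega^h\}=0$. The rest of $U'$ is $\cO_\infty(\tau^{-0.94})$ for $t\le\tau/2$. Moreover $\Lambda\psi^h=\cO(\tau^{-1})$, and this improves to $\cO(\tau^{-3})$ for $t\ge\tau/2$.
\end{itemize}

Let $\chi_1$ rise smoothly from $0$ to $1$ on $[t_1,t_1+1]$, and set $U^0=\chi_1U'+(1-\chi_1)\Wo$. On this unit interval $\Lambda^{-1}(U'-\Wo)=\cO(\tau^{-1.8})$. Here we use $|\Theta_1(t+\tau)-S|\lesssim\tau^{-2.9}$, Lemma \ref{lem:quiet}, and \eqref{eq:ancient} for the modes $k=0$ of $f_b$. So the residual of $U^0$ is supported in $I_1$ and has order $1.8$.

\step{Step 2 (the induction):}
A \emph{correction of order} $\beta$ is a pair $(f,g)$ which is continuous in time, vanishes for $t\le t_1$, and satisfies
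\begin{gather*}
f=\cO_\infty(\tau^{1-\beta}),\qquad\res\Lambda^{-1}f=\cO_\infty(\tau^{-\beta}),\\
g=\cO(\tau^{0.06-\beta}),\qquad\Lambda^{-1}g,\ \Lambda\tD^{-1}g=\cO(\tau^{-\beta}).
\end{gather*}
Suppose that $\bar U-U^0$ is a correction of order $1.8$. Then on $I_1$
\begin{align}
\label{eq:background}
\begin{split}
\bar\theta&=\theta^\circ+aSA(\Theta_1(t-\tau)-1)\cos(\tau y+x)+\cO_\infty(\tau^{-0.6}),\\
\bar\omega&=-aSAw_1(t-\tau)\sin(\tau y+x)+\cO_\infty(\tau^{-0.9}),\qquad\Lambda\psi'=\cO(\tau^{-1.6}).
\end{split}
\end{align}
For $t\le t_1$ the wave $\Wo$ is estimated as in the third item above. This proves (c). At $t=\tau$, a low mode is either resonant with $|p|_\tau\le\mu_p$, or it satisfies $|p|_\tau\ge\tau/2$. In the frame of time $\tau$, the change of coordinates at that time does not depend on $\tau$. This proves (b).

Now let the residual of $\bar U$ have order $\beta\ge1.8$. We construct a correction of order $\beta$ which raises this order to $\beta+0.6$. Finitely many repetitions then give (a). Put $\delta=\tau^{1-\beta}$.

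First, let $(f^1,g^1)$ solve \eqref{eq:bvp} on $I_1$ with $c=0$, $g_0=0$ and sources $-(\bar R_1,\bar R_2)$. By \eqref{eq:background}, Lemma \ref{lem:bvp} applies with the weights $(1+\mu_p/\rho)^s$, if $\rho$ is large depending on $s$ and $\tau$ is large. So $\Lambda^{-1}f^1=\cO_\infty(\tau^{-\beta})$ and $g^1=\cO(\tau^{-\beta})$. However, $f^1(t_1)\ne0$, and we have omitted the term $\{\Psi,f^1\}$.

To repair this we add $(f^3,g^3)=\chi_1\Pi\varphi$. Here $\varphi=\cO_\infty(\delta)$ is real, is supported on low modes with $|m|<|k|$, and will be chosen in Step 3. With $\phi^3=\Delta_t^{-1}g^3$, we define $f^2$ by
\begin{align}
\label{eq:f2}
\dt f^2+\{\psi^h,f^1+f^2\}+\{\phi^3,\theta^\circ\}=0,\qquad f^2(t_1)=-f^1(t_1).
\end{align}
The operators $\Phi_{t,s}$ preserve rapid decay in $\mu_p$, uniformly in $\tau$. Hence $f^2=\cO_\infty(\delta)$. The correction will be
\[
(f^1,g^1)+(f^2,\cG f^2)+(f^3,g^3).
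\]

\step{Step 3 (choosing the pulses):}
We claim that $\varphi$ can be chosen such that the resonant values $f_p^2(s_p)$ of the low modes with $-1<m/k\le1$ are $\cO_\infty(\delta\tau^{-2})$. Since all functions are real, it suffices to consider $k\ge1$. The contribution of $\varphi$ to these values is
\[
(\cT\varphi)_p=-\Big(\int_{t_1}^{s_p}\Phi_{s_p,t}\{\phi^3,\theta^\circ\}\,dt\Big)_p .
\]

Up to an error $\cO_\infty(\delta\tau^{-0.9})$ we may replace $\xi/\tau$ by $m$ in $\Phi$ and in the bracket, so that $\xi'$ becomes a parameter. With the same error we may restrict each pulse to times within $\tau^{0.9}$ of its $\tau m/k$. We may also replace $h(t)$ by $0$ or $h$ for $|t|\ge\tau^{0.9}$. The pulses then act in the order of their slopes $m/k$. Those of negative slope act on $SA\operatorname{Re}(e^{-ix}e^{i\tau y})$, and those of positive slope act on $SA\operatorname{Re}(Fe^{i\tau y})$. Pulses with $m=0$ may be counted in the second group, since for them $h(t)$ cancels between $\Phi_{s_p,t}$ and $\theta^\circ$.

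A pulse at $(k,m)$ with $k>|m|$ thus excites the modes $(k,m)\pm(j,1)$. Here $j=-1$ if $m<0$, and $j\le1$ if $m\ge0$. In both cases $k>jm$. Among the excited modes with positive horizontal frequency, those with the plus sign therefore have a larger slope than the pulse. Those with the minus sign have a smaller slope, so their resonant values are not affected. Pulses with $k<0$ contribute only if they precede the reversal, and then only to modes with $m\ge1$.

For fixed $\xi'$ write $\varphi_m(x)=\sum_{k>|m|}\varphi_{k,m}e^{ikx}$. We have shown that $\cT\varphi=\cT_0\varphi+\cO_\infty(\delta\tau^{-0.9})$, where
\begin{align*}
(\cT_0\varphi)_{k,m}&=\tfrac{SA}2(k+m)\varphi_{k+1,m-1},&&-k<m\le0,\\
(\cT_0\varphi)_{k,m}&=\tfrac{SA}{2i}\big(\varphi_{m-1}'F-(m-1)\varphi_{m-1}F'\big)_k+Z_{k,m},&&1\le m\le k .
\end{align*}
The term $Z=\cO_\infty(\delta)$ depends only on the pulses of negative slope.

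The first line determines these pulses, and with them $Z$. For the second line, let $m\ge1$ and let $G(x)$ have frequencies $k\ge m$. The function $F^m-a^me^{imx}$ has frequencies $k<m$, and its product with $\overline F^m$ has mean $1-a^{2m}\ge1-a^2$. Adding a multiple of it to $G$, we obtain $\tilde G$ such that $\tilde G\overline F^m$ is mean-free. Since $|F|=1$,
\[
\tilde\varphi=F^{m-1}\p_x^{-1}(\tilde G\overline F^m)\qquad\text{solves}\qquad\tilde\varphi'F-(m-1)\tilde\varphi F'=\tilde G .
\]
We now discard the frequencies $k\le m-1$ of $\tilde\varphi$. By \eqref{eq:F}, they can reach a frequency $\ge m$ only through the product of $e^{i(m-1)x}$ and $ae^{ix}$. For this product the two terms cancel. The remaining part of $\tilde\varphi$ is the required $\varphi_{m-1}$.

Each derivative of $F^m$ costs a factor $m$, so this right inverse of $\cT_0$ preserves the classes $\cO_\infty$. Restricting it to low modes causes a negligible error. Applying it three times, each time to the remaining error, proves the claim.

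\step{Step 4 ($f^2$ satisfies the assumptions of Lemma \ref{lem:quiet}):}
Let $p$ be resonant at time $t$. Its resonant value is controlled by Step 3, or it vanishes if $k=m=0$. We integrate \eqref{eq:f2} from $s_p$ to $t$, using that $|p|_s\lesssim|p|_t$ in between.

Consider the contribution of a mode $q$ of $\phi^3$ to $|p|_t^{-1}f_p^2$. By \eqref{eq:bracket}, the times at which $q$ is not resonant give at most
\[
C\delta\tau^{-1}\int_{|q|_s\ge\tau^{0.95}}|q|_s^{-3}ds\le C\delta\tau^{-2.9}.
\]
If $q$ is resonant at time $s$, then $s\le\tau-\tau^{0.99}$, and $p-q$ is resonant with doubled thresholds. Hence $p-q\ne\pm(1,\tau)$, and $\theta^\circ_{p-q}=\vartheta_{p-q}$ is controlled by \eqref{eq:onesided}.

The term $\{\psi^h,f^1+f^2\}$ preserves $\xi$ and has size $|\xi|\tau^{-1}\jb s^{-4}|f^1+f^2|$. If $m\ne0$, then $|s|\ge\tau^{0.99}$ and its integral is $\cO_\infty(\delta\tau^{-2.9})$. If $m=0$, then $\xi=\xi'$ and we first obtain $\cO_\infty(\delta\tau^{-1})$. Thus the modes $m=0$ of $\jb s^{-1}(f^1+f^2)$ are $\cO_\infty(\delta\tau^{-1})$ for $|s|\le\tau^{0.9}$. Inserting this bound improves the integral to $\cO_\infty(\delta\tau^{-2})$.

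Altogether $\res\Lambda^{-1}f^2=\cO_\infty(\delta\tau^{-2})$. So Lemma \ref{lem:quiet} applies, and we have constructed a correction of order $\beta$.

\step{Step 5 (the new residual):}
By \eqref{eq:rule} and \eqref{eq:background}, the remaining terms have the following orders.
\begin{itemize}
\item The term $\{\psi',f^1+f^2\}$ has order $\beta+0.6$.
\item The terms $\{\phi^3,\bar\theta-\theta^\circ\}$ and $\{\phi^3,\bar\omega\}$ have order $\beta+0.6$. Here we use that the wave terms in \eqref{eq:background} are $O(d^{-2})$, while the pulses are centered at $d\ge\tau^{0.99}$.
\item The terms containing $\tD^{-1}\cG f^2$, and the term $\{\Psi,\cG f^2\}$, have order $\beta+0.89$.
\item The terms $\{\Psi,f^3\}$ and $\{\Psi,g^3\}$ have order $\beta+1$. The same holds for the errors which $\dot\chi_1$ and $\eta$ cause in the equations of the pulses, because $|q|_t\ge\tau/2$ for all pulse modes $q$ at those times.
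\item The terms quadratic in the correction have order $2\beta-1\ge\beta+0.8$.
\end{itemize}
This completes the induction.
\end{proof}

In this construction the cut-off error of each pulse is removed by a smaller and earlier pulse. Read forward in time, this is the echo chain which produces the displacement.

\subsection{Compensating Errors by the Initial Data}

Errors of size $\tau^{-M}$ are not negligible, so Q2 is not yet answered. We now show that a suitable control prevents their growth.

\begin{prop}
\label{prop:shadow}
There is an absolute constant $C_1$ with the following property. Let $\bar U$ be as in Proposition \ref{prop:approx} with $\tau$ large, and take Sobolev norms in the frame of time $-\tau$. Let $e$, $R_1$ and $R_2$ be real and mean-free, with
\[
\mathsf n=\|e\|_{H^{-2}}+\|R_1\|_{L^1H^{-2}}+\|R_2\|_{L^2H^{-2}}<\infty .
\]
Then there is a real control $b'$, supported in $|p|_0\le\tau^{C_1}$, such that the solution $(f,g)$ of the linearization of \eqref{eq:B} at $\bar U$, with sources $(R_1,R_2)$ and initial data $V_Ab'+e$, satisfies
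\[
\|b'\|+\|(f,g)\|_{L^\infty H^{-2}}+\|g\|_{L^2H^{-1}}\le\tau^{C_1}\mathsf n .
\]
\end{prop}

\begin{proof}
Changes of frame or of coordinates cost only factors $\tau^C$. We allow complex $b'$ and take real parts at the end.

We may also ignore the condition on the support. Indeed, suppose that the estimate holds with a factor $\tau^C$. For large $C_1$, truncating $b'$ changes the data by at most $\mathsf n/2$ in $H^{-2}$. We treat this change as a new $e$, iterate, and sum a geometric series.

\step{Step 1 (smoothing the sources):}
Consider the vector field of $\Psi$ in the variables $(x,\tau y)$. By (c) it is bounded in $L^1_tC^{10}$, uniformly in $\tau$. Hence the flow of the stream function $\bar\psi$ of $\bar U$ has $C^9$ norm at most $\tau^C$. Let $Z^s=L^1H^s\times L^2H^{s-1}$. For $|s|\le4$, the system
\[
\dt f+\{\bar\psi,f\}=R_1,\qquad\dt g-\nu\Delta_tg-\p_xf=R_2
\]
with initial data $e$ therefore satisfies
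\begin{align}
\label{eq:crude}
\|(f,g)\|_{L^\infty H^s}+\|g\|_{L^2H^{s+1}}\le\tau^C\big(\|e\|_{H^s}+\|(R_1,R_2)\|_{Z^s}\big).
\end{align}
The omitted terms of the linearization are $\{\phi,\bar\theta\}+\alpha\p_x\phi$ and $\{\bar\psi,g\}+\{\phi,\bar\omega\}$. They obey the same bound in $Z^{s+1}$. After six iterations we may thus assume that $e=0$ and $\|(R_1,R_2)\|_{Z^4}\le\tau^C\mathsf n$.

Since $\|\bar\omega\|_{L^\infty}\le\nu/2$, solutions of the full linearization satisfy
\[
\tfrac d{dt}\|g\|^2+\tfrac\nu2\|\nabla_tg\|^2\lesssim\|f\|^2+\|R_2\|^2 .
\]
So it suffices to bound $\|b'\|$ and $\|f\|_{L^\infty L^2}$.

\step{Step 2 (small fibers of the old wave):}
From now on frequencies refer to the frame of time $0$. The fibers of $\Wo$ are then labeled by $\xi+k\tau$, and they decouple on $[-\tau,t_1]$. On this interval we apply Lemma \ref{lem:cross}(i) to the part of the sources with $|\xi+k\tau|<\tau^{0.99}$. We continue the resulting solution beyond $t_1$ by the procedure of Step 1. After subtracting it, we may assume in addition that
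\begin{align}
\label{eq:support}
R_{1,p}(t)=R_{2,p}(t)=0\qquad\text{if }t\le t_1\text{ and }|\xi+k\tau|<\tau^{0.99}.
\end{align}

\step{Step 3 (conditions before and after the reversal):}
We pass to adapted coordinates and let $s_p$ refer to $I$. Set $L=\tau^{1/2}$ and
\[
\cD=\big\{p:\varrho_p\le L,\ |k|\ge|\xi|/\tau-\tfrac1{10}\big\},\qquad\cD'=\{p\in\cD:|\xi+k\tau|\ge\tau^{0.99}\}.
\]
We will make the resonant values vanish on $\cD$. A mode with $|k|\ge|\xi|/\tau-\frac1{10}$ is called \emph{late} if $k\xi>0$, and \emph{early} otherwise. For $p\in\cD$ let $(\cC f)_p=f_p$ if $p$ is early, and $(\cC f)_p=(e^{i\xi h/\tau}f)_p$ if $p$ is late. The operators $\Phi_{t,s}$ are uniformly bounded with respect to $\|\varrho^{\pm1}\cdot\|$. Hence
\begin{align}
\label{eq:Cbound}
\|\cC f\|\lesssim\min(\|f\|,L\|\varrho^{-1}f\|).
\end{align}

We claim that $\cC$ has a bounded right inverse. In the fiber $\xi=0$ there are no late modes, and the case $\xi<0$ follows by conjugation. Let $\xi>0$ and $n=\max(0,\lceil\xi/\tau-\frac1{10}\rceil-1)$. The late modes are those with $k>n$, and the early modes satisfy $k\le-n$. With $\lambda=\xi/\tau-n\in(0,\frac{11}{10}]$ we have the Wiener-Hopf factorization
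\[
e^{i\xi h/\tau}=e^{2inx}\,\overline B^n\,(1+ae^{2ix})^\lambda(1+ae^{-2ix})^{-\lambda}.
\]
Given $G(x)$, let
\[
u=e^{-2inx}B^n(1+ae^{2ix})^{-\lambda}\,1_{k>n}\big[(1+ae^{-2ix})^\lambda G\big].
\]
Then $u$ has only frequencies $k>-n$, and $1_{k>n}(e^{i\xi h/\tau}u)=1_{k>n}G$. Moreover $\|u\|\lesssim\|G\|$, because $|B|=1$. So we may first prescribe all early modes and then correct the late ones.

We apply this to $c\in\ell^2(\cD')$, extended by zero. This gives a smooth $f_0$, linear in $c$, with $\cC f_0=c$ and $\|f_0\|\lesssim\|c\|$. All modes with $|\xi+k\tau|<\tau^{0.99}$ are early, so $f_0$ vanishes on them.

Let $b'$ be the control which Lemma \ref{lem:cross}(ii) assigns to $f_0$, and let $(f,g)$ be the corresponding solution. Then $f(-\tau)=f_0+\cJ Pz$. We split $\cJ Pz$ at $|k|=\tau^{0.6}$ and use \eqref{eq:spread} and \eqref{eq:Cbound}. This yields
\begin{align}
\label{eq:data}
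\begin{gathered}
\|f(-\tau)\|\lesssim\|c\|,\qquad\|\Lambda^{-2}g(-\tau)\|\lesssim\tau^{-1.98}\|c\|,\\
\|\cC f(-\tau)-c\|\le C\tau^{-0.03}\|c\|.
\end{gathered}
\end{align}
For $p\in\cD\setminus\cD'$ we have $s_p\le t_1$, so \eqref{eq:support} gives $f_p(s_p)=0$ for every $c$. The remaining conditions $f_p(s_p)=0$, $p\in\cD'$, form a finite square linear system for $c$. We will show that every solution of this system satisfies
\begin{align}
\label{eq:apriori}
\|c\|+\|f\|_{L^\infty L^2}\le\tau^C\|(R_1,R_2)\|_{Z^4}.
\end{align}
Applied with vanishing sources, this estimate shows that the system is invertible. So it proves the proposition.

\step{Step 4 (transport estimates):}
Define
\[
\sigma_p(t)^2=1+\varrho_p/L+|p|_t/\tau,\qquad E(u)=\|u\|_{L^\infty L^2}+[\sigma^{-1}u]_\infty .
\]
We claim that
\begin{align}
\label{eq:transport}
\dt u+\{\Psi,u\}=Q\quad\Longrightarrow\quad E(u)\lesssim\|u(-\tau)\|+[\sigma Q]_1 .
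\end{align}
The energy identity gives $\|u\|_{L^\infty L^2}^2\le\|u(-\tau)\|^2+2E(u)[\sigma Q]_1$. Next we integrate $\p_s|u_p|^2$ between $t$ and the nearer end point of $I$. There $|s-t|\le|s|$, and thus $|p|_s\le2\jb s|p|_t$. Together with $|p|_s\le2\tau\varrho_p$ this gives $|p|_s\le2\tau\min(\jb s,L)\sigma_p(t)^2$. Writing the bracket in divergence form and summing over $p$, we find
\[
[\sigma^{-1}u]_\infty^2\lesssim\Big(1+\tau\int_I\min(\jb s,L)\|\nabla_s\Psi\|_{L^\infty}ds\Big)\|u\|_{L^\infty L^2}^2+E(u)[\sigma Q]_1 .
\]
We have $\|\nabla_s\psi^h\|_{L^\infty}\lesssim\tau^{-1}\jb s^{-3}$, and $\psi'$ contributes at most $C\tau^{-0.1}$ to the first factor. This proves \eqref{eq:transport}.

If $Q=0$, we further claim that
\begin{align}
\label{eq:traces}
\big\|(u_p(s_p))_{p\in\cD}-\cC u(-\tau)\big\|\le C\tau^{-0.1}\|u(-\tau)\| .
\end{align}
We integrate the equation from $s_p$ to $-\tau$ for early modes, and from $s_p$ to $\tau$ for late modes. On these intervals $|p|_s\lesssim L\jb s$. The resulting change has norm
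\[
\lesssim L\int_I\jb s\|\nabla_s\Psi\|_{L^\infty}ds\ \|u(-\tau)\|\le C\tau^{-0.1}\|u(-\tau)\| .
\]
Moreover, Duhamel's formula with respect to $\Phi_{t,s}$ gives
\[
\big\|\varrho^{-1}\big(u(\tau)-e^{i\xi h/\tau}u(-\tau)\big)\big\|\lesssim\big(\tau\|\nabla_t\psi'\|_{L^1L^\infty}+\tau^{-3}\big)\|u(-\tau)\|\le C\tau^{-0.6}\|u(-\tau)\| .
\]
Since $\varrho_p\le L$ on $\cD$, \eqref{eq:traces} follows.

\step{Step 5 (closing the estimate):}
The function $f$ solves the equation in \eqref{eq:transport} with $Q=R_1-\{\phi,\bar\theta\}-\alpha X\phi$. We split it into the parts generated by $f(-\tau)$ and by $Q$. On $\cD$ their resonant values add up to zero, and $\sigma_p(s_p)\lesssim1$. So \eqref{eq:data}, \eqref{eq:transport} and \eqref{eq:traces} give
\[
\|c\|+E(f)\lesssim[\sigma Q]_1 .
\]

Let $\gamma_p=\varrho_p^{-1}(1+\varrho_p/L)^{1/2}$. Then $\gamma_{p+q}\le\varrho_q\gamma_p$ and $\sigma_{p+q}\lesssim\varrho_q\sigma_p$. Furthermore,
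\begin{align}
\label{eq:weights}
\frac{\sigma_p}{|p|_t}\lesssim\gamma_p\quad\text{for all }p,\qquad\frac{\gamma_p\sigma_p}{|p|_t}\lesssim\frac1\tau\quad\text{for }p\notin\cD .
\end{align}
The first bound follows from $|p|_t\ge\varrho_p/4$. For the second, either $\varrho_p>L$ and $\gamma_p^2\le2/\tau$, or $\varrho_p\le L$ and $|p|_t\ge\tau/10$ on $I$.

By \eqref{eq:bracket}, \eqref{eq:metric}, (c) and the first bound in \eqref{eq:weights},
\[
[\sigma Q]_1\lesssim(|A|\tau+1)[\gamma g]_1+\tau^C\|(R_1,R_2)\|_{Z^4}.
\]
On the other hand, we apply Lemma \ref{lem:bvp} with the source $R_1-\{\Psi,f\}$. The resonant values vanish on $\cD$. Outside of $\cD$ they are controlled by the second bound in \eqref{eq:weights}. Also $[\gamma\Lambda^{-1}\{\Psi,f\}]_1\lesssim\|f\nabla_t\Psi\|_{L^1L^2}\lesssim\tau^{-1}E(f)$. Therefore
\[
[\gamma g]_1\lesssim\tau^{-1}(E(f)+\|c\|)+\tau^C\|(R_1,R_2)\|_{Z^4}.
\]
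Combining these estimates, we obtain
\[
\|c\|+E(f)\lesssim(|A|+\tau^{-1})(\|c\|+E(f))+\tau^C\|(R_1,R_2)\|_{Z^4}.
\]
All norms are finite, since $(f,g)\in L^\infty H^4$. The implicit constant depends only on $\alpha$ and $\nu$. For $\epsilon_0$ small this proves \eqref{eq:apriori}.
\end{proof}

\section{The Nonlinear Equations}
\label{sec:nonlinear}

It remains to answer Q3. We let each cycle be much shorter than the previous one. The remains of earlier reversals then oscillate so fast that they are small in negative Sobolev spaces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $N\ge2$. Let $A_j=(aS)^{j-J}\epsilon_0$ for $1\le j\le J$. We fix $J$ so large that $\|W_{A_1}(0)\|_{H^N}\le\epsilon/4$.

\step{Step 1 (time scales):}
We take $\tau_{j-1}=\tau_j^{n_j}$ and $M_j=2n_j$ for $1\le j\le J$. The integers $n_1,\dots,n_J$ are chosen in this order, subject to
\[
n_j\ge\max(n_0,15C_1N_j),\qquad N_1=N,\qquad N_{j+1}=s(M_j).
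\]
Here $n_0$ is an absolute constant, so large that all factors $\tau_j^C$ below are at most $\tau_{j-1}^{0.01}$. Finally we take the integer $\tau_J$ sufficiently large.

Let $T_1=0$ and $T_{j+1}=T_j+2\tau_j$. On $[T_j,T_{j+1}]$ we take norms in the frame of time $T_j$. Let $\delta_j=\tau_{j-1}^{-5/3}$, and let $\mathcal B_j$ be the set of real controls supported in $|p|_0\le\tau_j^{C_1}$ with $\|b\|\le\delta_j$. This is a ball in a finite-dimensional space, and its elements satisfy
\[
\|b\|_{H^{N_j}}\le\tau_j^{C_1N_j}\delta_j\le\tau_{j-1}^{-1.6}.
\]

Let $\mathbf b=(b_1,\dots,b_J)\in\prod_j\mathcal B_j$ and $b_{J+1}=0$. We denote by $U=(\theta,\omega)$ the solution of \eqref{eq:B} with
\[
U(0)=W_{A_1}(0)+V_{A_1}b_1 .
\]
These data are smooth and satisfy the smallness condition of the theorem. Let $\bar U_j$ be the approximate solution of Proposition \ref{prop:approx} with parameters $A_j$, $\tau_j$, $M_j$ and control $b_{j+1}$, shifted to $[T_j,T_{j+1}]$. Its residual has norm at most $\tau_{j-1}^{-2}$.

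On this interval the difference $(f,g)=U-\bar U_j$ solves the linearization at $\bar U_j$. With $\phi=\Delta_t^{-1}g$, its sources and initial data are
\begin{gather*}
R_1=-\{\phi,f\}-\bar R_1,\qquad R_2=-\{\phi,g\}-\bar R_2,\\
(f,g)(T_j)=V_{A_j}b_j+e_j,\qquad e_j:=U(T_j)-W_{A_j}(0)-V_{A_j}b_j .
\end{gather*}

\step{Step 2 (choosing the controls):}
Set
\[
\mathsf n_j(t)=\|e_j\|_{H^{-2}}+\|R_1\|_{L^1((T_j,t);H^{-2})}+\|R_2\|_{L^2((T_j,t);H^{-2})}.
\]
Take the cut-off $\chi$ of Section \ref{sec:reverse} with values in $[0,1]$. We multiply $e_j$ by $\chi(\tau_{j-1}^{1.7}\mathsf n_j(T_j))$, and the sources by $\chi(\tau_{j-1}^{1.7}\mathsf n_j(t))$. The truncated quantities depend continuously on $\mathbf b$, and their total norm is at most $2\tau_{j-1}^{-1.7}$.

For $b'\in\mathcal B_j$, let $(f',g')$ solve the linearization at $\bar U_j$ with the truncated sources, and with initial data $V_{A_j}b'$ plus the truncated $e_j$. Let $\mathcal S_j(\mathbf b)$ be the set of those $b'$ for which
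\begin{align}
\label{eq:close}
\|(f',g')\|_{L^\infty H^{-2}}+\|g'\|_{L^2H^{-1}}\le\delta_j .
\end{align}
This set is convex. It is non-empty by Proposition \ref{prop:shadow}, since $2\tau_j^{C_1}\tau_{j-1}^{-1.7}\le\delta_j$. The graph of $\mathcal S_j$ is closed, because weak limits of solutions solve the limiting linear problem, which has a unique solution, and the norms are lower semicontinuous.

Kakutani's theorem \cite{Ka} states that a set-valued self-map of a compact convex subset of $\R^n$ has a fixed point if it has a closed graph and non-empty convex values. We may therefore fix $\mathbf b$ with $b_j\in\mathcal S_j(\mathbf b)$ for all $j$.

\step{Step 3 (the truncations are inactive):}
We show by induction on $j$ that
\begin{align}
\label{eq:induction}
\|e_j\|_{H^{-i}}\le C(\tau_{j-1}^{-i}+\tau_{j-1}^{-1.8})\quad(i=1,2),\qquad\|\theta(T_j)\|_{L^\infty}+\|\omega(T_j)\|\le C,
\end{align}
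and that $(f,g)$ satisfies \eqref{eq:close} on $[T_j,T_{j+1}]$. For $j=1$ we have $e_1=0$, so \eqref{eq:induction} holds.

Assume \eqref{eq:induction}. Let $[T_j,t^*]\subset[T_j,T_{j+1}]$ be the maximal interval on which
\begin{align}
\label{eq:bootstrap}
\mathsf n_j(t)\le\tau_{j-1}^{-1.7},\qquad\|f(t)\|_{L^\infty}\le\|f(T_j)\|_{L^\infty}+1 .
\end{align}
On this interval nothing is truncated. Hence $(f,g)=(f',g')$ with $b'=b_j$, and \eqref{eq:close} holds. Since $\theta$ is bounded, \eqref{eq:energy} gives $\|\omega\|_{L^\infty L^2}\le C$ and $\|g\|_{L^2H^1}\le\tau_j^C$. By interpolation,
\begin{align}
\label{eq:velocity}
\|\nabla\phi\|_{L^2L^2}\le\tau_j^C\delta_j,\qquad\|\nabla\phi\|_{L^2H^{1.1}}\le\tau_j^C\delta_j^{0.45}=\tau_j^C\tau_{j-1}^{-0.75}.
\end{align}
In two dimensions, multiplication by a function in $H^{1.1}$ is bounded on $H^{-1}$. The divergence form of the bracket thus gives
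\begin{align}
\label{eq:product}
\|\{\phi,u\}\|_{H^{-2}}\lesssim\|\nabla\phi\|_{H^{1.1}}\|u\|_{H^{-1}},\qquad\|\{\phi,u\}\|_{H^{-1}}\lesssim\|\nabla\phi\|\,\|u\|_{L^\infty}.
\end{align}

We apply \eqref{eq:crude} with $s=-1$. The terms $\{\phi,\theta\}+\alpha\p_x\phi$ and $\{\bar\psi,g\}+\{\phi,\bar\omega\}$, as well as the residual, have norm at most $\tau_j^C\delta_j$ in $Z^{-1}$. The term $\{\phi,g\}$ is absorbed, by \eqref{eq:velocity} and \eqref{eq:product}. Therefore
\begin{align}
\label{eq:Hminus1}
\|(f,g)\|_{L^\infty H^{-1}}\le\tau_j^C\tau_{j-1}^{-1}.
\end{align}
Using \eqref{eq:product} once more, we obtain
\[
\mathsf n_j(t^*)\le C\tau_{j-1}^{-1.8}+\tau_j^C\tau_{j-1}^{-1.75}\le\tfrac12\tau_{j-1}^{-1.7}.
\]
Moreover $\dt f+\{\psi,f\}=-\{\phi,\bar\theta\}-\alpha\p_x\phi-\bar R_1$. By \eqref{eq:velocity} and (a), the right-hand side has norm at most $\frac12$ in $L^1L^\infty$. Both inequalities in \eqref{eq:bootstrap} are thus strict at $t^*$, and so $t^*=T_{j+1}$.

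By \eqref{eq:Hminus1}, $\|(f,g)(T_{j+1})\|_{H^{-1}}\le\tau_j^{-2}$ also in the frame of time $T_{j+1}$. Together with Proposition \ref{prop:approx}(b), this proves \eqref{eq:induction} for $j+1$.

\step{Step 4 (conclusion):}
On $[T_J,T_J+1]$ we have $\bar U_J(t)=W_{\epsilon_0}(t-T_J)$. Since $\alpha\ne0$, \eqref{eq:ode} shows that neither $\Theta_1$ nor $w_1$ vanishes identically on $[0,1]$. So on this interval the velocity of the wave has $L^2L^2$ norm at least $2\epsilon_*$, and its temperature has $L^2H^{-2}$ norm at least $2\epsilon_*$. Here $\epsilon_*>0$ depends only on $\alpha$ and $\nu$. By \eqref{eq:close} and \eqref{eq:velocity}, the solution $U$ differs from the wave by at most $\tau_J^C\delta_J\le\epsilon_*$ in these norms. The theorem follows with $T=T_J$.
\end{proof}

\end{document}
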